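\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\Cc}{C_{\mathrm{c}}^{\infty}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The area law for Hadamard states]{On the area law for the entanglement of Hadamard states}
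\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hadamard states, area law, mutual information, wave-type operators, Dirac-type operators}

\begin{document}

\begin{abstract}
We prove the area law for the entanglement of linear quantum fields on an arbitrary globally hyperbolic spacetime of dimension $n\geq3$.
If two regions, one of them relatively compact, are separated by a gap of width $\eps$ along a compact spacelike surface $\Gamma$, then their mutual information is asymptotic to a universal constant times $\Area(\Gamma)/\eps^{n-2}$.
This holds for normally hyperbolic and Dirac-type operators on vector bundles, in every quasifree Hadamard state and in every state of finite relative entropy with respect to one.
No ultraviolet cutoff, symmetry, or condition at infinity is needed.
For the Hadamard states in this class we also show that all divergences of the mutual information, including the subleading ones, are independent of the state and determined by the germ of the geometry at $\Gamma$.
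Differences of entanglement entropies between quasifree Hadamard states are shown to be finite.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A linear field equation on a globally hyperbolic spacetime determines an algebra of observables, but no vacuum.
Its place is taken by the class of Hadamard states, whose two-point functions are characterised by their wavefront sets~\cite{Rad}.
These states come from Feynman propagators with a positivity property.
The microlocal construction is due to Duistermaat and H\"ormander~\cite{DH}.
It was carried over to normally hyperbolic and Dirac-type operators on vector bundles by Islam and Strohmaier~\cite{IS}, and completed by Fewster and Strohmaier~\cite{FS}.
The Hadamard condition says that the short-distance correlations of a state are universal.
Their best known expected consequence is the area law.

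Bombelli, Koul, Lee and Sorkin~\cite{BKLS} and Srednicki~\cite{Sre} found that the entanglement entropy of a region, computed with an ultraviolet cutoff, is proportional to the area of its boundary.
This suggested an origin for the entropy of black holes.
Susskind and Uglum~\cite{SU} proposed that the divergences of this entropy are absorbed by renormalising the gravitational couplings.
For that to work, the divergences have to be local and must not depend on the state.
This is a real restriction, as Marolf and Wall~\cite{MW} have argued.
In the continuum theory the entropy of a region is infinite, so these statements need a reformulation.
The accepted one leaves a gap of width $\eps$ between the region and its complement, and uses the mutual information of the two sides~\cite{CH,CHMY}.
This quantity is defined intrinsically, as a relative entropy.

Much less has been proved.
Hollands and Sanders~\cite{HS} obtained a lower bound of area type for the distillable entanglement.
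For Dirac ground states on static spacetimes they bounded the relative entropy of entanglement from above by an area term times a logarithm.
Widely separated regions were studied in~\cite{HIS}, and finiteness of the mutual information was derived from modular nuclearity in~\cite{PW}.
Longo and Xu~\cite{LX} computed the mutual information of chiral fermions, and Xu~\cite{Xu} studied its singular limits for massive fermions.
Finster, Lottner and Sobolev~\cite{FLS} proved an area law for the Dirac vacuum in Minkowski spacetime with a momentum cutoff.
We are not aware of an earlier proof of the asymptotic area law for the continuum theory on a general spacetime.

Our method is as follows.
Positivity of the two-point function gives a family $Z_t$, $0\leq t<1$, of scalar products on the Cauchy data.
The mutual information of a quasifree state is an average over $t$ of the mutual informations of the \emph{classical} Gaussian fields with covariances $Z_t$.
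Each of these is a function of the angles between two subspaces of a Hilbert space.
Angles can be counted by the min-max principle, and the count is stable under changes of the scalar product that are small or compact.
The Hadamard condition therefore allows a comparison with a product geometry, where variables separate and Weyl's law produces the area.
The main difficulty is uniformity as the angles tend to zero and as $t\to1$, where $Z_t$ degenerates.

We obtain three results.
The first is the area law, with its exact coefficient (Theorem~\ref{thm:area}).
The second is that the whole divergent part of the mutual information is local and state independent (Theorem~\ref{thm:local}).
The third is the existence of finite entropy differences (Theorem~\ref{thm:diff}).
We do not compute the subleading divergences, and we do not treat gauge theories or interacting fields.

\section{The setup and the main results}\label{sec:setup}

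Let $(M,g)$ be a globally hyperbolic spacetime of dimension $n\geq3$ and signature $(-,+,\ldots,+)$.
We fix a smooth spacelike Cauchy hypersurface $\Sigma$, with unit normal $\nu$ and induced metric $h$, and put $d:=n-2$.
Two classes of fields will be treated in parallel.
In each of them the Cauchy data are sections of a real vector bundle $F\to\Sigma$, and $\sr$ denotes the number of degrees of freedom.

\begin{itemize}
\item[(B)] \emph{Bosons.}
The field equation is given by a formally selfadjoint normally hyperbolic operator on a real vector bundle $E\to M$ with a positive-definite metric.
Here $F:=E|_\Sigma\oplus E|_\Sigma$, $\sr:=\rk E$, and
\[
[\phi(u),\phi(v)]=\ri\sigma(u,v),\qquad \sigma(u,v):=\int_\Sigma\big(\langle u_0,v_1\rangle-\langle u_1,v_0\rangle\big).
\]
Complex hermitian bundles are included by regarding them as real bundles.

\item[(F)] \emph{Fermions.}
The field equation is given by a first-order operator $D$ on a complex bundle $E$ such that $-D^2$ is normally hyperbolic.
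We assume that $D$ is formally selfadjoint for a non-degenerate hermitian form $(\cdot|\cdot)$, and that $(\sigma_D(\nu^\flat)\cdot|\cdot)$ is positive-definite.
Here $F$ is the real bundle underlying $E|_\Sigma$, or its real subbundle for a Majorana field, with the real part of this scalar product.
We have $\sr:=\frac12\rk_\R F$ and $\{\phi(u),\phi(v)\}=2\langle u,v\rangle_{L^2}$.
\end{itemize}

For open $O\subset\Sigma$, the Weyl or Clifford algebra over $\Cc(O;F)$ is the field algebra of the domain of dependence of $O$.
All states are assumed regular in case (B) and even in case (F).
The two-point function of a state $\rho$ is the non-negative hermitian form $\lambda(u,v):=\rho(\phi(u)^*\phi(v))$ on complexified Cauchy data.
It is \emph{Hadamard} if the twisted wavefront set of the corresponding bidistribution on $M$ consists of pairs of lightlike covectors of positive frequency.
Quasifree states are understood to have vanishing one-point function.
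Quasifree Hadamard states exist in both cases~\cite{IS,FS}.

\subsection{Mutual information}

A \emph{finite subsystem} of $O$ is a finite-dimensional subspace $V\subset\Cc(O;F)$ that is symplectic in case (B) and of even dimension in case (F).
A state $\rho$ restricts to a density matrix $\rho_V$, with entropy $S(\rho_V):=-\tr\rho_V\log\rho_V$.
The relative entropy of two states on $O$ is
\[
S_O(\rho\|\omega):=\sup_V\,\tr\rho_V(\log\rho_V-\log\omega_V).
\]
The supremum is an increasing limit.
By martingale convergence it agrees with Araki's relative entropy~\cite{Ara,OP}.

\begin{definition}
The \emph{mutual information} of disjoint open sets $O_1,O_2\subset\Sigma$ is
\[
I_\rho(O_1:O_2):=S_{O_1\cup O_2}\big(\rho\,\|\,\rho|_{O_1}\otimes\rho|_{O_2}\big),
\]
where the tensor product is graded in case (F), see~\cite{AM}.
\end{definition}

If finite subsystems have finite entropy, this is the increasing limit of $S(\rho_{V_1})+S(\rho_{V_2})-S(\rho_{V_1\oplus V_2})$ over the finite subsystems $V_i$ of $O_i$.

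Let $\Gamma\subset\Sigma$ be a compact two-sided hypersurface without boundary.
Let $x$ be the signed distance to $\Gamma$, and $U_\delta:=\{|x|<\delta\}\cong\Gamma\times(-\delta,\delta)$ for $\delta\leq\delta_0$.
We consider disjoint open sets $A,B\subset\Sigma$ such that $\overline A$ is compact and
\[
\overline A\cap\overline B=\Gamma,\qquad A\cap U_{\delta_0}=\{0<x<\delta_0\},\qquad B\cap U_{\delta_0}=\{-\delta_0<x<0\}.
\]
The basic example is a relatively compact domain $A$ with smooth boundary and $B=\Sigma\setminus\overline A$.
For $0<\eps<\delta_0$ we open a gap of width $\eps$ by setting
\[
A_\eps:=A\setminus\overline{U_{\eps/2}},\qquad B_\eps:=B\setminus\overline{U_{\eps/2}}.
\]
A state $\rho$ is called \emph{admissible} if $S_{A\cup B}(\rho\|\omega)<\infty$ for some quasifree Hadamard state $\omega$.
Every quasifree Hadamard state is admissible, and so is every state dominated by a multiple of one.
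Admissible states need be neither quasifree nor Hadamard.

\subsection{The area law}

Let $I_2(\ell)$ be the mutual information of two half-lines at distance $\ell$ in two-dimensional Minkowski spacetime.
It is taken in the vacuum of a field of unit mass, which is a real scalar field in case (B) and a Majorana field in case (F).
Define
\begin{equation}\label{eq:kappa}
\kappa_n:=\frac1{(2\pi)^{d}}\int_{\R^{d}}I_2(|\eta|)\,\rd\eta .
\end{equation}

\begin{theorem}[Area law]\label{thm:area}
We have $0<\kappa_n<\infty$.
In every admissible state $\rho$ the mutual information $I_\rho(A_\eps:B_\eps)$ is finite, and
\[
\lim_{\eps\to0}\eps^{n-2}\,I_\rho(A_\eps:B_\eps)=\sr\,\kappa_n\Area(\Gamma).
\]
\end{theorem}

The coefficient depends only on the dimension and the statistics.
Formula~\eqref{eq:kappa} is the one predicted by dimensional reduction for parallel planes in Minkowski spacetime; see Casini and Huerta~\cite{CH}, who also evaluate it numerically.

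We call $(M,g,\Sigma,A,B)$, together with the bundle and the operator, a \emph{configuration}.
Two configurations \emph{agree near the entangling surface} if all their data, including the time orientation, are isomorphic on spacetime neighbourhoods of $\Gamma$ and $\Gamma'$.

\begin{theorem}[Locality of the divergences]\label{thm:local}
Suppose that two configurations agree near the entangling surface.
Let $\rho$ and $\rho'$ be admissible states for them, with Hadamard two-point functions.
Then
\[
\lim_{\eps\to0}\big(I_{\rho'}(A'_\eps:B'_\eps)-I_\rho(A_\eps:B_\eps)\big)
\]
exists and is finite.
\end{theorem}

Thus a single subtraction, depending only on the germ of the configuration at $\Gamma$, renormalises the mutual information of all these states.
This is the property assumed in~\cite{SU,CHMY}.
What remains after the subtraction is described by the next result.
An increasing sequence of finite subsystems \emph{exhausts} $O$ if its union is dense in $\Cc(O;F)$.

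\begin{theorem}[Entropy differences]\label{thm:diff}
Let $\omega,\omega'$ be quasifree Hadamard states of the same field and let $O\subset\Sigma$ be open and relatively compact.
Then
\[
\Delta S(O):=\lim_{k\to\infty}\big(S(\omega'_{V_k})-S(\omega_{V_k})\big)
\]
exists, is finite, and is the same for all sequences $(V_k)$ exhausting $O$.
If $\overline B$ is compact, then
\[
\lim_{\eps\to0}\big(I_{\omega'}(A_\eps:B_\eps)-I_\omega(A_\eps:B_\eps)\big)=\Delta S(A)+\Delta S(B)-\Delta S(A\cup B).
\]
\end{theorem}

Throughout, $\equiv$ denotes equality modulo smooth kernels.
The Schatten classes are denoted by $\mathfrak S_p$ and their quasinorms by $\|\cdot\|_p$.
We use that $\|\cdot\|_p^p$ is subadditive for $0<p\leq1$.
The letters $C,c$ stand for positive constants that do not depend on $\eps$, $s$ or $t$.

\section{Entropy of quasifree states}

\subsection{Angles between subspaces}

Let $Z$ be the scalar product of a complex Hilbert space, and write $Z(u):=Z(u,u)$.
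For closed subspaces $\cX,\cY$ let $K\colon\cY\to\cX$ be the orthogonal projection.
For $0<s<1$ let $\sN(s)$ be the dimension of the spectral subspace of $|K|$ for $(s,1]$.
Apply the min-max principle to $\left(\begin{smallmatrix}0&K\\K^*&0\end{smallmatrix}\right)$.
It shows that $\sN(s)$ is the supremum of the dimensions of the subspaces of $\cX\times\cY$ whose non-zero elements satisfy
\begin{equation}\label{eq:minmax}
Z(u+v)<(1-s)\big(Z(u)+Z(v)\big).
\end{equation}
We put
\begin{equation}\label{eq:j}
j(\cX,\cY):=\int_0^1\sN(s)\,\frac{2s\,\rd s}{1-s^2}\in[0,\infty].
\end{equation}
If $K$ is compact, with singular values $s_1\geq s_2\geq\ldots$, then $j=-\sum_i\log(1-s_i^2)$.
This is the formula of Gelfand and Yaglom~\cite{GY} for the mutual information of two families of complex Gaussian variables.

By~\eqref{eq:minmax}, both $\sN$ and $j$ increase with the subspaces and are continuous along increasing sequences with dense union.
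If $\dim\cY<\infty$, then $j(\cX,\cY)$ is the logarithm of the ratio of the determinants of the forms $Z$ and $\dist(\cdot,\cX)^2$ on $\cY$.
For a third subspace $\cZ$, define $j(\cX,\cY|\cZ)$ by projecting $\cX$ and $\cY$ onto $\cZ^\perp$.
Inserting the form $\dist(\cdot,\cZ)^2$ into the ratio gives the chain rule
\begin{equation}\label{eq:chain}
j(\cX+\cZ,\cY)=j(\cZ,\cY)+j(\cX,\cY|\cZ).
\end{equation}
It extends to all $\cY$ by monotone convergence.
Closures are understood where necessary.

\subsection{An integral formula}

Decompose a two-point function as $\lambda=\mathsf s+\mathsf a$, with $\mathsf s$ real and symmetric and $\mathsf a$ imaginary and antisymmetric.
The conjugate form $\bar\lambda=\mathsf s-\mathsf a$ is also non-negative.
In case (B) we have $\mathsf a=\frac\ri2\sigma$, and in case (F) the form $\mathsf s$ is the $L^2$ product.
In both cases $\|u\|^2:=\mathsf s(u,u)$ is positive-definite.
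For $0\leq t<1$ set
\begin{equation}\label{eq:Z}
Z_t:=\mathsf s+t\,\mathsf a=\tfrac{1+t}2\lambda+\tfrac{1-t}2\bar\lambda,\qquad\text{so that}\qquad(1-t)\|u\|^2\leq Z_t(u)\leq2\|u\|^2.
\end{equation}
Let $\cH$ be the completion of the complexified Cauchy data in $\|\cdot\|$, and $\cH(O)$ the closure of the data supported in $O$.
We write $j_t(O_1,O_2)$ for $j(\cH(O_1),\cH(O_2))$ computed with $Z_t$, and similarly for the conditional quantity.
Finally, define a measure on $(0,1)$ by
\[
\rd\sm(t):=\tfrac12\,\rd t\quad\text{in case (B)},\qquad \rd\sm(t):=\tfrac12\,t^{-2}\,\rd t\quad\text{in case (F)}.
\]

\begin{proposition}\label{prop:formula}
Let $\omega$ be quasifree and let $V$ be a finite subsystem.
Then
\begin{equation}\label{eq:entropy}
S(\omega_V)=c_0\dim V+\int_0^1\log\det(Z_t|_V)\,\rd\sm(t),
\end{equation}
where $c_0$ is a numerical constant and the determinant is taken in a symplectic, respectively orthonormal, basis.
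If $\lambda$ is a distribution and $O_1,O_2$ are disjoint, then
\begin{equation}\label{eq:formula}
I_\omega(O_1:O_2)=\int_0^1j_t(O_1,O_2)\,\rd\sm(t).
\end{equation}
\end{proposition}

\begin{proof}
The usual normal forms reduce~\eqref{eq:entropy} to $\dim V=2$.
In case (B) we then have $\det Z_t=(\mu^2-t^2)/4$ with $\mu\geq1$, and the entropy is
\[
\tfrac{\mu+1}2\log\tfrac{\mu+1}2-\tfrac{\mu-1}2\log\tfrac{\mu-1}2=1+\frac12\int_0^1\log\frac{\mu^2-t^2}4\,\rd t.
\]
In case (F) we have $\det Z_t=1-t^2\mu^2$ with $0\leq\mu\leq1$, and the entropy is
\[
-\tfrac{1+\mu}2\log\tfrac{1+\mu}2-\tfrac{1-\mu}2\log\tfrac{1-\mu}2=\log2+\frac12\int_0^1\log(1-t^2\mu^2)\,\frac{\rd t}{t^2}.
\]
If $V_i$ is a finite subsystem of $O_i$, the union of such bases of $V_1$ and $V_2$ is such a basis of $V_1\oplus V_2$.
Moreover
\[
\log\det Z_t|_{V_1}+\log\det Z_t|_{V_2}-\log\det Z_t|_{V_1\oplus V_2}=j_t(V_1,V_2).
\]
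This proves~\eqref{eq:formula} for finite subsystems.
The general case follows by monotone convergence along exhausting sequences.
\end{proof}

Formula~\eqref{eq:entropy} is a variant of the resolvent representations of the entropy used in~\cite{CH,LX}.
Its advantage here is that the integrand of~\eqref{eq:formula} has a variational description.

\subsection{States that are not quasifree}

The next estimate reduces our theorems to quasifree states.
The first step of its proof is the standard treatment of non-Gaussianity~\cite{GPB,MM}.

\begin{proposition}\label{prop:nongauss}
Let $\omega$ be quasifree with $I_\omega:=I_\omega(O_1:O_2)<\infty$, and suppose that $\mathsf S:=S_{O_1\cup O_2}(\rho\|\omega)<\infty$.
Then
\begin{equation}\label{eq:stable}
|I_\rho-I_\omega|\leq5\,\mathsf S+3\,(\mathsf S\,I_\omega)^{1/2}.
\end{equation}
Let $\tilde\rho$ be the quasifree state with the two-point function of $\rho$, and put $\Theta(O):=S_O(\rho\|\tilde\rho)$.
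Then $\Theta(O_1\cup O_2)\leq\mathsf S$ and
\begin{equation}\label{eq:theta}
I_\rho=I_{\tilde\rho}+\Theta(O_1\cup O_2)-\Theta(O_1)-\Theta(O_2).
\end{equation}
\end{proposition}

\begin{proof}
All the entropic quantities are increasing limits, so we may work on a finite subsystem $V=V_1\oplus V_2$.
In case (B) the distribution of each $\phi(u)$ in $\rho$ has finite relative entropy with respect to a Gaussian measure.
Hence $\rho$ has finite second moments and finite entropy.

The logarithm of a faithful quasifree density matrix is a quadratic expression in the fields.
It has the same expectation in $\rho$ and in $\tilde\rho$.
Consequently
\begin{equation}\label{eq:pyth}
S(\rho\|\tilde\rho)=S(\tilde\rho)-S(\rho),\qquad S(\rho\|\omega)=S(\rho\|\tilde\rho)+S(\tilde\rho\|\omega).
\end{equation}
Moreover, $S(\tilde\rho\|\omega)+S(\tilde\rho)-S(\omega)$ is linear in the difference of the two-point functions.
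Since the relative entropy is minimal at $\tilde\rho=\omega$, this linear term is the differential of the entropy at $\omega$.
Let $Z_t'$ be the forms of $\tilde\rho$.
Differentiating~\eqref{eq:entropy}, we obtain
\begin{equation}\label{eq:rel}
S(\tilde\rho\|\omega)=\int_0^1\cD(Z'_t|Z_t)\,\rd\sm(t),\qquad \cD(Z'|Z):=\tr(Z^{-1}Z'-1)-\log\det(Z^{-1}Z').
\end{equation}
If $\omega$ or $\tilde\rho$ is pure in some modes, then $\rho$ is in the same pure state in these modes.
They split off, and~\eqref{eq:pyth} and~\eqref{eq:rel} remain valid.
Applying~\eqref{eq:pyth} to $V$, $V_1$ and $V_2$ proves~\eqref{eq:theta}.
By monotonicity of the relative entropy, it also gives $|I_\rho-I_{\tilde\rho}|\leq S(\rho\|\tilde\rho)$.

Now fix $t$ and omit it from the notation.
Let $Z_\oplus$ be the block-diagonal part of $Z$.
Put $\cD:=\cD(Z'|Z)$, and let $\cD_i$ be the same quantity for the restrictions to $V_i$.
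These are classical relative entropies, so $0\leq\cD_i\leq\cD$.
Let $j$ and $j'$ be the informations of $V_1,V_2$ for $Z$ and $Z'$.
Then
\[
j'+\cD_1+\cD_2=\cD(Z'|Z_\oplus)=j+\cD+\tr XY,
\]
where $X:=Z^{1/2}Z_\oplus^{-1}Z^{1/2}-1$ and $Y:=Z^{-1/2}Z'Z^{-1/2}-1$.
The non-zero eigenvalues of $X$ are the numbers $\pm s_i$.
Hence $\|X\|\leq1$ and $\|X\|_2^2\leq2j$.
We have $\cD=\tr(Y-\log(1+Y))$, and $y-\log(1+y)\geq\frac14\min(y^2,|y|)$ for $y>-1$.
Splitting the spectrum of $Y$ at $1$ gives $Y=Y_1+Y_2$ with $\|Y_1\|_2^2\leq4\cD$ and $\|Y_2\|_1\leq4\cD$.
Thus $|j'-j|\leq5\cD+3(j\cD)^{1/2}$.
Integration in $t$, the Cauchy--Schwarz inequality and~\eqref{eq:pyth} yield~\eqref{eq:stable}.
\end{proof}

\section{Localisation near the entangling surface}

In this section and the next, $\lambda$ is the two-point function of a quasifree Hadamard state $\omega$.

\subsection{Cauchy data of Hadamard states}

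Let $\mathsf H$ denote the Sobolev scale $H^{1/2}\oplus H^{-1/2}$ in case (B), and $L^2$ in case (F).
Principal symbols of matrices of operators are taken with the corresponding weights.
Put $(\mathsf c,\varsigma):=(\mathsf a,-1)$ in case (B) and $(\mathsf c,\varsigma):=(\mathsf s,1)$ in case (F).
Then $\lambda+\varsigma\bar\lambda=2\mathsf c$ is the commutator or anticommutator, and $\mathsf c$ is an invertible bundle map.

\begin{lemma}\label{lem:cauchy}
There are classical pseudodifferential operators $\Pi^\pm$ on $\Sigma$, of order zero with respect to $\mathsf H$, such that
\[
\Pi^++\Pi^-=1,\qquad\Pi^+\Pi^-\equiv0,\qquad\lambda\equiv2\mathsf c\,\Pi^+,\qquad\bar\lambda\equiv2\varsigma\mathsf c\,\Pi^-.
\]
Their kernels can be supported arbitrarily close to the diagonal, and their full symbols are determined locally by the configuration.
The principal symbol of $Z_t$ is
\begin{equation}\label{eq:symbol}
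\frac12\begin{pmatrix}|\xi|_h&\ri t\\-\ri t&|\xi|_h^{-1}\end{pmatrix}\ \text{ in case (B)},\qquad 1+t\,\frac{\gamma(\xi)}{|\xi|_h}\ \text{ in case (F)}.
\end{equation}
Here $\gamma(\xi)$ is the symbol of the Dirac Hamiltonian.
It is hermitian and linear in $\xi$, and $\gamma(\xi)^2=|\xi|_h^2$.
\end{lemma}

\begin{proof}
This is known, see~\cite{Jun,GW,Ger} for (B) and~\cite{Hol,GS} for (F).
We recall the argument.
In Gaussian normal coordinates near a compact part of $\Sigma$, the Cauchy data evolve by a system $\partial_\tau u=\ri H(\tau)u$ of first order with respect to $\mathsf H$.
Its principal symbol has exactly the two eigenvalues $\pm|\xi|$.
The decoupling lemma~\cite[Ch.~IX, \S1]{Tay} extends the two eigenprojections to operators $\Pi^\pm(\tau)$ which, modulo smoothing operators, are complementary projections commuting with $\partial_\tau-\ri H$.
Their symbols are computed recursively from that of $H$.

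Inserting $\Pi^\pm(0)$ splits the spacetime commutator or anticommutator into two parts.
Their wavefront sets lie over the two halves of the light cone.
By the Hadamard condition, $\lambda$ and $\varsigma\bar\lambda$ give another such splitting.
The difference of two splittings has its wavefront set over both halves, and is therefore smooth.
Restricting to $\Sigma$ proves the assertions.
\end{proof}

It follows from the lemma that
\begin{equation}\label{eq:param}
E_t:=\big((1+t)^{-1}\Pi^++\varsigma(1-t)^{-1}\Pi^-\big)\mathsf c^{-1}
\end{equation}
is a parametrix of $Z_t$, and that the smooth kernels $(1-t)(1-E_tZ_t)$ form a bounded family.
Thus only one power of $1-t$ is lost, however many derivatives are gained.

Part (i) of the next lemma goes back to Verch~\cite{Ver}.
Part (ii) is the reason why no assumption at infinity is needed.

\begin{lemma}\label{lem:far}
Let $\psi\in\Cc(\Sigma)$.
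\begin{enumerate}
\item[(i)] On data supported in a fixed compact set, $\|\cdot\|$ is equivalent to the norm of $\mathsf H$.
Multiplication by $\psi$ is bounded on $\cH$.
\item[(ii)] Let $\chi$ be smooth, constant outside a compact set, and zero near the support of $\psi$.
Then the forms $(u,v)\mapsto Z_t(\psi u,\chi v)$ on $\cH$ are bounded in $\mathfrak S_p$ for every $p>0$, uniformly in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only case (B) needs a proof.
Lemma~\ref{lem:cauchy} gives $\|u\|\leq C\|u\|_{\mathsf H}$ for data supported in a fixed compact set.
Positivity of $\lambda$ and $\bar\lambda$ gives
\[
|\sigma(\psi u,v)|=|\sigma(u,\psi v)|\leq2\|u\|\,\|\psi v\|\leq C\|u\|\,\|v\|_{\mathsf H}.
\]
Since $\sigma$ identifies $\mathsf H$ with its dual, $\|\psi u\|_{\mathsf H}\leq C\|u\|$ for all $u$.

(ii) Choose $\Pi^\pm$ such that $\Pi^\pm\psi u$ vanishes on the support of $\chi$.
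Then $\mathsf c(\Pi^+\psi u,\chi v)=0$, and so
\[
\lambda(\psi u,\chi v)=\lambda(\Pi^-\psi u,\chi v)-\varsigma\bar\lambda(\Pi^+\psi u,\chi v).
\]
The Cauchy--Schwarz inequality for $\lambda$ and $\bar\lambda$ bounds this by $C\,k(\psi u)^{1/2}\|v\|$, where $k(w):=\lambda(\Pi^-w)+\bar\lambda(\Pi^+w)$.
The form $k$ has a smooth kernel, because $\lambda\Pi^-\equiv0\equiv\bar\lambda\Pi^+$.
By (i), the form $u\mapsto k(\psi u)$ on $\cH$ therefore lies in every Schatten class.
This proves the claim for $\lambda$, and complex conjugation gives it for $\bar\lambda$.
\end{proof}

\subsection{Conditioning on a buffer}

We show next that, given the field on a buffer, the two sides of the buffer share only finitely much information.

\begin{lemma}\label{lem:markov}
Let $O_1,O_2\subset\Sigma$ be open, with $\overline{O_1}$ compact, and put $\Omega:=O_1\cap O_2$.
Suppose that the closed sets $\overline{O_1\setminus\Omega}$ and $\overline{O_2\setminus\Omega}$ are disjoint and that their union contains $\partial\Omega$.
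Then
\[
\int_0^1j_t(O_1,O_2|\Omega)\,\rd\sm(t)<\infty.
\]
\end{lemma}

\begin{proof}
Let $\cX_i$ be the $Z_t$-orthogonal complement of $\cH(\Omega)$ in $\cH(O_i)$.
We must estimate the singular values $s_i$ of the form $Z_t$ on $\cX_1\times\cX_2$.
Choose a real $\chi\in\Cc(\Sigma)$ that equals $1$ near $\overline{O_1\setminus\Omega}$ and $0$ near $\overline{O_2\setminus\Omega}$.
For $u\in\cX_1$ and $v\in\cX_2$, both $(1-\chi)u$ and $\chi v$ lie in $\cH(\Omega)$.
This has two consequences.

First, $u$ is the projection of $\chi(u+v)$ onto $\cH(\Omega)^\perp$.
Hence $Z_t(u)\leq C(1-t)^{-1}Z_t(u+v)$, and so
\begin{equation}\label{eq:gap}
1-s_1^2\geq c(1-t).
\end{equation}
Second,
\begin{equation}\label{eq:comm}
Z_t(u,v)=Z_t(\chi u,v)-Z_t(u,\chi v).
\end{equation}

The compact set $\overline{O_1}$ is covered by $\Omega$ and the interiors of $\{\chi=0\}$ and $\{\chi=1\}$.
Let $\psi,\psi_0,\psi_1$ be a subordinate partition of unity with compact supports.
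The contributions of $\psi_0u$ and $\psi_1u$ to the right-hand side of~\eqref{eq:comm} are $-Z_t(\psi_0u,\chi v)$ and $Z_t(\psi_1u,(1-\chi)v)$.
Both are covered by Lemma~\ref{lem:far}(ii).

For the remaining term, note that the distribution $Z_tu$ vanishes in $\Omega$.
If the kernel of~\eqref{eq:param} is supported close enough to the diagonal, this gives $\psi u=\psi(1-E_tZ_t)u$.
Thus $u\mapsto\psi u$ is the restriction of an operator whose $\mathfrak S_p$ quasinorm is $O((1-t)^{-1})$.
Passing from $\|\cdot\|$ to the norm of $Z_t$ costs another factor $(1-t)^{-1}$.
Taking $p=\frac14$, we obtain $\sum_is_i^{1/4}\leq C(1-t)^{-1/2}$.
Together with~\eqref{eq:gap}, this gives
\[
j_t(O_1,O_2|\Omega)\leq C\log\frac2{1-t}\,\sum_is_i^2\leq C\,s_1^{7/4}(1-t)^{-1/2}\log\frac2{1-t}.
\]
This is integrable in case (B).
In case (F) the $L^2$ part of $Z_t$ cancels in~\eqref{eq:comm}.
Hence $s_1\leq Ct$ for $t\leq\frac12$, which gives integrability at $t=0$ as well.
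\end{proof}

\subsection{Reduction to a collar}

For $\eps<\delta<\delta_0$ put $A^\delta_\eps:=A_\eps\cap U_\delta$ and $B^\delta_\eps:=B_\eps\cap U_\delta$.

\begin{proposition}\label{prop:collar}
For each $\delta<\delta_0$ we have
\[
I_\omega(A_\eps:B_\eps)=I_\omega(A^\delta_\eps:B^\delta_\eps)+R_\delta(\eps),
\]
where $R_\delta(\eps)$ is finite and has a finite limit as $\eps\to0$.
\end{proposition}

\begin{proof}
Let $O:=A_\delta$ and $\Omega:=\{\delta/2<x<\delta\}$, so that $A_\eps=O\cup A^\delta_\eps$.
For open $W\supset\Omega$ put $m_t(W):=j_t(O,W|\Omega)$.
The chain rule~\eqref{eq:chain}, applied in $\cH$ and in $\cH(\Omega)^\perp$, gives
\begin{align*}
j_t(A_\eps,B_\eps)&=j_t(A^\delta_\eps,B_\eps)+j_t(O,B_\eps|A^\delta_\eps),\\
m_t(A^\delta_\eps\cup B_\eps)&=m_t(A^\delta_\eps)+j_t(O,B_\eps|A^\delta_\eps).
\end{align*}
Both $m_t(A^\delta_\eps\cup B_\eps)$ and $m_t(A^\delta_\eps)$ increase as $\eps$ decreases.
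Both are bounded by $m_t((A\cap U_\delta)\cup B)$, which is integrable by Lemma~\ref{lem:markov}.
By~\eqref{eq:formula}, the quantities $I_\omega(A_\eps:B_\eps)$ and $I_\omega(A^\delta_\eps:B_\eps)$ therefore differ by a convergent term.

The same argument replaces $B_\eps$ by $B^\delta_\eps$.
The buffer is now $\{-\delta<x<-\delta/2\}$, and Lemma~\ref{lem:markov} is applied with $O_1=U_\delta\setminus\Gamma$ and $O_2=B_\delta$.
\end{proof}

\section{The area law}

Let $\sN^\delta_\eps(s,t)$ be the counting function of the pair $\cH(A^\delta_\eps),\cH(B^\delta_\eps)$ for $Z_t$.
We determine its asymptotics by the variational method of Birman and Solomyak~\cite{BS}.

In case (F) it is convenient to double the system.
Throughout this section we replace $Z_t$ by $Z_t\oplus Z_{-t}$ and $\sr$ by $2\sr$.
Since $Z_{-t}=\overline{Z_t}$, this simply doubles the counting function.

\subsection{The two-dimensional field}

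Put $D_x:=-\ri\partial_x$ and $\Lambda:=(1+D_x^2)^{1/2}$ on $\R$.
The forms $Z_t$ of the two-dimensional vacua are
\begin{equation}\label{eq:2d}
\frac12\begin{pmatrix}\Lambda&\ri t\\-\ri t&\Lambda^{-1}\end{pmatrix}\ \text{ in case (B)},\qquad1+t(\sigma_3D_x+\sigma_2)\Lambda^{-1}\ \text{ in case (F)},
\end{equation}
where $\sigma_2,\sigma_3$ are Pauli matrices.
Let $\sN_2(s,t;\ell,L)$ be their counting function for the intervals $(\ell/2,L)$ and $(-L,-\ell/2)$, with $L\leq\infty$.
It is non-increasing in $\ell$, and it increases to $\sN_2(s,t;\ell,\infty)$ as $L\to\infty$.

\begin{lemma}\label{lem:2d}
Uniformly in $L$, we have
\[
\sN_2(s,t;\ell,L)\leq C\big(s(1-t)\big)^{-1/4}\ell^{-1/2}\mathrm e^{-c\ell}.
\]
Moreover, $\sN_2(1-\beta,0;\ell,L)=0$ if $0<\beta\leq c\min(\ell,1)$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:whitney}(ii) with $p=\frac14$ and from~\eqref{eq:Z}.
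For the second, take a smooth function $\chi$ that equals $1$ on the first interval and $0$ on the second, with $|\chi|\leq1$ and $|\chi'|\leq C/\ell$.
By interpolation between $L^2$ and $H^1$, and by duality, it acts on $H^{\pm1/2}(\R)$ with norm at most $C\min(\ell,1)^{-1/2}$.
Since $u=\chi(u+v)$, the inequality~\eqref{eq:minmax} cannot hold for $1-s\leq c\min(\ell,1)$.
\end{proof}

\subsection{The product model}

We identify $U_{\delta_0}$ with a part of the cylinder $\Gamma\times\R$, which we equip with the metric $h|_\Gamma+\rd x^2$.
We identify $F$ isometrically with the pullback of $F|_\Gamma$.
On the cylinder we define forms $Z^0_t$ as follows.

In case (B), let $\Delta_\Gamma\geq0$ be a connection Laplacian on $E|_\Gamma$.
We use the first matrix in~\eqref{eq:2d} with $\Lambda$ replaced by $(1+\Delta_\Gamma+D_x^2)^{1/2}$.
Let $m_i^2$ be the eigenvalues of $1+\Delta_\Gamma$, with $m_i>0$.

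In case (F), put $\gamma_0:=\gamma(\rd x)|_\Gamma$.
Choose a formally selfadjoint differential operator $D_\Gamma$ on $\Gamma$ with principal symbol $\gamma|_{T^*\Gamma}$.
Replacing it by $\frac12(D_\Gamma-\gamma_0D_\Gamma\gamma_0)$, we may assume that it anticommutes with $\gamma_0$.
Set
\[
\tilde\gamma:=\begin{pmatrix}\gamma_0&0\\0&-\gamma_0\end{pmatrix},\qquad
\tilde D:=\begin{pmatrix}D_\Gamma&1\\1&-D_\Gamma\end{pmatrix},\qquad
H:=\tilde\gamma D_x+\tilde D,\qquad Z^0_t:=1+tH|H|^{-1}.
\]
Then $\tilde\gamma$ and $\tilde D$ anticommute, and $\tilde D^2\geq1$.
Let $m_i$ be the positive eigenvalues of $\tilde D$, with orthonormal eigenvectors $e_i$.
On the span of $e_i$ and $\tilde\gamma e_i$, the operator $H$ is unitarily equivalent to $\sigma_3D_x+m_i\sigma_2$.

In both cases $Z^0_t$ is a classical pseudodifferential operator whose principal symbol agrees with~\eqref{eq:symbol} over $\Gamma$.
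It is the direct sum of two-dimensional vacuum forms with masses $m_i\geq1$.
After rescaling $x$ in each summand, its counting function for $A^\delta_\eps,B^\delta_\eps$ is
\begin{equation}\label{eq:sum}
\sN^{0,\delta}_\eps(s,t)=\sum_i\sN_2(s,t;\eps m_i,\delta m_i).
\end{equation}
Weyl's law reads
\begin{equation}\label{eq:weyl}
\#\{i:m_i\leq\mu\}\sim\frac{\sr\Area(\Gamma)}{(2\pi)^d}\operatorname{vol}\{\eta\in\R^d:|\eta|\leq\mu\}\qquad(\mu\to\infty).
\end{equation}
Since $m_i\geq1$, the left-hand side is at most $C\mu^d$ for all $\mu>0$.

\begin{lemma}\label{lem:model}
For all $\delta$, $s$ and $t$,
\[
\lim_{\eps\to0}\eps^d\,\sN^{0,\delta}_\eps(s,t)=\mathsf L(s,t):=\frac{\sr\Area(\Gamma)}{(2\pi)^d}\int_{\R^d}\sN_2(s,t;|\eta|,\infty)\,\rd\eta<\infty.
\]
\end{lemma}

\begin{proof}
Fix $L\leq\infty$ and put $\Phi(\ell):=\sN_2(s,t;\ell,L)$.
This function is non-increasing and integer-valued, and $\Phi(|\eta|)$ is integrable by Lemma~\ref{lem:2d}.
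Write $\Phi$ as a sum of characteristic functions of intervals.
Then~\eqref{eq:weyl} and dominated convergence give
\[
\eps^d\sum_i\Phi(\eps m_i)\longrightarrow\frac{\sr\Area(\Gamma)}{(2\pi)^d}\int_{\R^d}\Phi(|\eta|)\,\rd\eta.
\]
The choice $L=\infty$ bounds~\eqref{eq:sum} from above.
A finite $L$ bounds it from below, once the finitely many terms with $\delta m_i<L$ are omitted.
These terms are $O(\eps^{-1/2})=o(\eps^{-d})$.
Now let $L\to\infty$.
\end{proof}

\subsection{A uniform bound}

\begin{lemma}\label{lem:dom}
There is a function $\Psi(s,t)$ with
\[
\int_0^1\!\!\int_0^1\Psi(s,t)\,\frac{2s\,\rd s}{1-s^2}\,\rd\sm(t)<\infty
\]
such that $\eps^d\,\sN^\delta_\eps(s,t)\leq\Psi(s,t)$ whenever $\eps<\delta\leq\delta_0/2$.
\end{lemma}

\begin{proof}
By monotonicity we may take $\delta=\delta_0/2$.
Lemma~\ref{lem:whitney}(i), Lemma~\ref{lem:far}(i) and~\eqref{eq:Z} give
\begin{equation}\label{eq:b1}
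\eps^d\,\sN^\delta_\eps(s,t)\leq C\big(s(1-t)\big)^{-1/4}.
\end{equation}
A better bound is needed near $s=1$.
On $\cH(U_\delta)$ we have $c(1-t)Z^0_0\leq Z_t\leq CZ^0_0$.
Hence~\eqref{eq:minmax} gives
\[
\sN^\delta_\eps(s,t)\leq\sN^{0,\delta}_\eps(1-\beta,0),\qquad\beta:=C\,\frac{1-s}{1-t},
\]
provided that $\beta<1$.
If $\beta$ is smaller than a suitable constant, Lemma~\ref{lem:2d} shows that only the terms with $\eps m_i\leq C\beta$ contribute to~\eqref{eq:sum}.
Each of them is at most $C(\eps m_i)^{-1/2}$.
Their sum is at most $C\eps^{-d}\beta^{d-1/2}$, by the bound following~\eqref{eq:weyl}.
Since $d\geq1$, we conclude that
\begin{equation}\label{eq:b2}
\eps^d\,\sN^\delta_\eps(s,t)\leq C\Big(\frac{1-s}{1-t}\Big)^{1/2}\qquad\text{if }1-s\leq c(1-t).
\end{equation}
In case (F) the two subspaces are orthogonal in $L^2$.
Therefore $s_1\leq t/(1-t)$, and $\sN^\delta_\eps(s,t)=0$ for $s\geq2t$.

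Let $\Psi$ be the smallest of these bounds.
Its integral in $s$ is at most $C(1-t)^{-1/4}\log\frac2{1-t}$.
In case (F) this integral is also $O(t^{7/4})$ as $t\to0$.
Hence it is integrable with respect to $\sm$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:area}}

We begin with the quasifree Hadamard state $\omega$.
Its mutual information is finite by Lemma~\ref{lem:dom}, Proposition~\ref{prop:collar} and monotonicity in $\eps$.

Fix $t$ and a small $\beta>0$.
The principal symbol of $Z_t-Z^0_t$ vanishes over $\Gamma$.
For all sufficiently small $\delta$, the restriction of this form to $\cH(U_\delta)$ is therefore the sum of a form bounded by $\frac\beta2Z^0_t$ and a compact form.
Consequently
\[
(1-\beta)Z^0_t\leq Z_t\leq(1+\beta)Z^0_t
\]
on a closed subspace of $\cH(U_\delta)$ of some finite codimension $k$.
This subspace does not depend on $\eps$.
We restrict~\eqref{eq:minmax} to pairs $(u,v)$ with both entries in it, and obtain
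\[
\sN^{0,\delta}_\eps(s+3\beta,t)-2k\leq\sN^\delta_\eps(s,t)\leq\sN^{0,\delta}_\eps(s-3\beta,t)+2k
\]
whenever $3\beta<\min(s,1-s)$.
The function $\mathsf L(\cdot,t)$ is monotone, so it is continuous outside a countable set.
At each point of continuity, Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:pointwise}
\lim_{\delta\to0}\liminf_{\eps\to0}\eps^d\,\sN^\delta_\eps(s,t)=\lim_{\delta\to0}\limsup_{\eps\to0}\eps^d\,\sN^\delta_\eps(s,t)=\mathsf L(s,t).
\end{equation}

By Proposition~\ref{prop:collar}, the upper and lower limits of $\eps^dI_\omega(A_\eps:B_\eps)$ equal those of $\eps^dI_\omega(A^\delta_\eps:B^\delta_\eps)$, for every $\delta$.
We express the latter by~\eqref{eq:formula} and~\eqref{eq:j}.
Lemma~\ref{lem:dom} allows us to apply Fatou's lemma in both directions as $\eps\to0$, and then dominated convergence as $\delta\to0$.
With~\eqref{eq:pointwise}, the result is
\[
\lim_{\eps\to0}\eps^dI_\omega(A_\eps:B_\eps)=\int_0^1\!\!\int_0^1\mathsf L(s,t)\,\frac{2s\,\rd s}{1-s^2}\,\rd\sm(t)=\sr\,\kappa_n\Area(\Gamma).
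\]
The last step uses Tonelli's theorem and~\eqref{eq:formula} for the two-dimensional field.
In case (F) the doubling has multiplied both sides by two, and we now undo it.

The integral is finite because $\mathsf L\leq\Psi$ almost everywhere.
It is positive because the kernels of~\eqref{eq:2d} do not vanish off the diagonal for $t>0$, so that $I_2>0$.

Finally, let $\rho$ be admissible, with reference state $\omega$.
The relative entropy on $A_\eps\cup B_\eps$ is bounded by that on $A\cup B$.
Hence~\eqref{eq:stable} gives
\[
I_\rho(A_\eps:B_\eps)=I_\omega(A_\eps:B_\eps)+O(\eps^{-d/2}),
\]
which completes the proof.\qed

\section{Entropy differences and the subleading divergences}

\subsection{Proof of Theorem~\ref{thm:diff}}

Fix a relatively compact open set $O_0$.
Near its closure, $k:=\lambda'-\lambda$ has a smooth kernel by Lemma~\ref{lem:cauchy}.
This is the only relation between the two states that we use.
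We have $Z'_t=Z_t+k$ in case (B) and $Z'_t=Z_t+tk$ in case (F).

For a closed subspace $\cY\subset\cH(O_0)$ that is invariant under complex conjugation, define $T_t$ on $\cY$ by $Z'_t(u,v)=Z_t(u,(1+T_t)v)$.
Put
\[
\vartheta_t(\cY):=\log\det(1+T_t).
\]
By Lemma~\ref{lem:far}(i) and~\eqref{eq:Z}, we have, uniformly in $\cY$,
\[
c(1-t)\leq1+T_t\leq C(1-t)^{-1},\qquad\|T_t\|_{1/4}\leq C(1-t)^{-1}.
\]
It follows that
\[
|\vartheta_t(\cY)|\leq C(1-t)^{-1/4}\log\frac2{1-t}.
\]
In case (F) we also need a bound at $t=0$.
Let $k_\cY$ be the compression of $k$ to $\cY$ in $L^2$.
Then $\vartheta_t(\cY)=t\tr k_\cY+O(t^2)$, uniformly in $\cY$.
The trace vanishes, because $k_\cY$ is imaginary and antisymmetric.
In both cases $|\vartheta_t(\cY)|$ therefore has an $\sm$-integrable majorant that does not depend on $\cY$.

Suppose that $\cY_i$ is an increasing sequence with dense union in $\cY$.
The $Z_t$-orthogonal projections onto $\cY_i$ converge strongly, so the compressions of $T_t$ converge in trace norm.
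Hence $\vartheta_t(\cY_i)\to\vartheta_t(\cY)$, and the integrals with respect to $\sm$ converge as well.
By~\eqref{eq:entropy}, this proves that for open $O\subset O_0$ the limit $\Delta S(O)$ exists and equals
\[
\Delta S(O)=\int_0^1\vartheta_t(\cH(O))\,\rd\sm(t).
\]
It also proves that $\Delta S$ is continuous along increasing unions of open subsets of $O_0$.

If $\overline B$ is compact, we take $O_0=A\cup B$ and exhaust $A_\eps$ and $B_\eps$ separately.
This gives
\[
I_{\omega'}(A_\eps:B_\eps)-I_\omega(A_\eps:B_\eps)=\Delta S(A_\eps)+\Delta S(B_\eps)-\Delta S(A_\eps\cup B_\eps).
\]
Letting $\eps\to0$ finishes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:local}}

The quasifree state $\tilde\rho$ with the two-point function of $\rho$ is Hadamard.
We apply~\eqref{eq:theta} to $A_\eps,B_\eps$.
Each of the three terms $\Theta$ is monotone in $\eps$, and is bounded because $\rho$ is admissible.
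Hence $I_\rho(A_\eps:B_\eps)-I_{\tilde\rho}(A_\eps:B_\eps)$ converges, and the same holds for $\rho'$.
We may therefore assume that both states are quasifree.

Choose $\delta$ so small that the two configurations agree near $\overline{U_\delta}$.
By Proposition~\ref{prop:collar}, we may replace both pairs of regions by $A^\delta_\eps,B^\delta_\eps$, at the cost of convergent terms.
The full symbols in Lemma~\ref{lem:cauchy} are determined locally, so $\lambda'-\lambda$ has a smooth kernel near $\overline{U_\delta}\times\overline{U_\delta}$.
The preceding proof, with $O_0=U_\delta$, shows that the remaining difference converges.\qed

\section{Examples}

\subsection{Klein--Gordon and connection d'Alembert operators}

The Klein--Gordon operator with any mass, curvature coupling and real potential belongs to case (B), with $\sr=1$.
Theorem~\ref{thm:area} shows that none of these parameters affects the leading coefficient.
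For the d'Alembertian of a unitary connection on a hermitian bundle of complex rank $k$ we have $\sr=2k$, whatever the curvature of the connection.

\subsection{Twisted Dirac operators}

In four dimensions, the Dirac operator twisted by a hermitian bundle of rank $k$ belongs to case (F), with $\sr=4k$.
Neither stationarity nor a mass gap is required.

\subsection{Black hole horizons}

Let $\Gamma$ be the bifurcation sphere of the Kruskal spacetime of mass $\mathsf M$.
Take for $B$ one exterior half of a static Cauchy hypersurface, and for $A$ a bounded shell on the other side.
The Hartle--Hawking state of a massive scalar field is quasifree and Hadamard~\cite{San}.
Hence
\[
I(A_\eps:B_\eps)\sim16\pi\mathsf M^2\,\kappa_4\,\eps^{-2}.
\]
In the same way, the theorems apply to the Unruh state~\cite{DMP} and to horizon cross-sections of dynamical black holes that lie in a spacelike Cauchy hypersurface.

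\subsection{Relative entropy of entanglement}

The relative entropy of entanglement~\cite{HS} is the infimum of the relative entropy over separable states.
It is therefore at most the mutual information.
In every admissible state it is thus $O(\eps^{2-n})$, with no logarithmic factor.

\appendix

\section{Singular values across a thin gap}

\begin{lemma}\label{lem:whitney}
Let $0<p\leq1$.
The following quasinorms are taken with respect to $\mathsf H$, and the bounds are uniform in $t$.
\begin{enumerate}
\item[(i)] For fixed $\delta<\delta_0$, the restriction of a Hadamard form $Z_t$ to $\cH(A^\delta_\eps)\times\cH(B^\delta_\eps)$ satisfies $\|\cdot\|_p^p\leq C\eps^{-d}$.
\item[(ii)] The restriction of the forms~\eqref{eq:2d} to data on $(\ell/2,\infty)\times(-\infty,-\ell/2)$ satisfies $\|\cdot\|_p^p\leq C\ell^{-1/2}\mathrm e^{-c\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a local estimate.
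Let $a,a'\in\{0,\pm\frac12\}$.
Let $k$ be a smooth kernel supported in a product of two balls of radius $\varrho\leq1$ in $\R^q$, and suppose that
\begin{equation}\label{eq:kernel}
|\partial^\alpha k|\leq C_\alpha\,\varrho^{-q-a-a'-|\alpha|}\qquad\text{for all }\alpha.
\end{equation}
After translating the balls to the origin, a Fourier series expansion gives
\[
k(z,z')=\varrho^{-q-a-a'}\sum_{l,l'\in\mathbb Z^q}c_{ll'}\,e_l(z/\varrho)\,e_{l'}(z'/\varrho).
\]
Here $e_l$ is an exponential multiplied by a fixed cutoff function.
The coefficients $c_{ll'}$ decrease rapidly, uniformly in $\varrho$.
We have
\[
\|e_l(\cdot/\varrho)\|^2_{H^{-a}}=C\varrho^{q+2a}\int_{\R^q}(\varrho^2+|\xi|^2)^{-a}\,|\hat e_l(\xi)|^2\,\rd\xi.
\]
For $q\geq2$ the integral is at most $C(1+|l|)$.
For $q=1$ there may be an additional factor $\log(2/\varrho)$.
Now sum the rank-one terms.
As a form on $H^a\times H^{a'}$, the kernel $k$ satisfies $\|k\|_p\leq C$ if $q\geq2$, and $\|k\|_p\leq C\log(2/\varrho)$ if $q=1$.

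(i) Here $q=n-1\geq2$.
The entry of $Z_t$ acting on $H^a\times H^{a'}$ is a pseudodifferential operator of order $a+a'>-q$.
The derivatives of order $\alpha$ of its kernel are therefore $O(\dist(z,z')^{-q-a-a'-|\alpha|})$ on compact sets.
Take a Whitney partition of unity on the complement of the diagonal.
It cuts the kernel into pieces that satisfy~\eqref{eq:kernel}, with dyadic $\varrho$ comparable to $\dist(z,z')$.

A piece can meet $A^\delta_\eps\times B^\delta_\eps$ only if $\varrho\geq c\eps$ and both balls lie within distance $C\varrho$ of $\Gamma$.
There are $O(\varrho^{-d})$ such pieces for each $\varrho$.
Subadditivity gives
\[
\|\cdot\|_p^p\leq C\sum_{\varrho\geq c\eps}\varrho^{-d}\leq C\eps^{-d}.
\]

(ii) Off the diagonal, the kernels are linear combinations of the Bessel function $K_0(|x-x'|)$ and its first two derivatives.
For $|x-x'|\leq1$ they satisfy the estimates used in (i), up to a logarithmic factor.
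There are $O(1)$ pieces for each dyadic $\varrho$ between $c\ell$ and $1$.
Their total contribution is bounded by a power of $\log(2/\ell)$ when $\ell\leq1$.
For $|x-x'|\geq1$ all derivatives decay exponentially.
A decomposition into unit squares bounds that part by $C\mathrm e^{-c\ell}$.
\end{proof}

\end{document}
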